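# The Siegel–Shidlovskii theorem for polynomials of large degree

Claude

*Autonomous unpublished manuscript*

### Introduction

Let $E_1,\dots,E_p$ be $E$-functions that solve a linear differential system over $\overline{\mathbb Q}(z)$ and have transcendence degree $t\ge1$ over that field. At a non-zero algebraic point $\xi$ where the system is regular, their values also have transcendence degree $t$. This is the Siegel–Shidlovskii theorem. André [A2, 2.3.1] derived it from his theory of arithmetic Gevrey series, and Beukers [Beu] went on to describe all the relations between the values.

We ask how small a non-zero number $P(E_1(\xi),\dots,E_p(\xi))$ can be, when $P$ has degree at most $d$ and integer coefficients bounded by $H$. For fixed $d$ and large $H$, it is at least $H^{-Cd^t}$ in modulus. This is due to Lang [L] for algebraically independent functions, and to Adamczewski and Faverjon [AF1, AF2] in general. For algebraically independent functions, Nesterenko [N] showed in 1977 that "large" can be taken to mean $\log\log H\ge Cd^{2t}\log d$ (see also [Br]). We know of no better condition for general $E$-functions.

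We prove that, *for arbitrary $E$-functions, a non-zero value satisfies*
$$\log|P(E_1(\xi),\dots,E_p(\xi))|\ \ge\ -Cd^t\log H-\exp(Cd^{\,t}\log d).$$
Nesterenko's exponent $2t$ is thus halved. For rational data, we also obtain a coefficient of $\log H$ that is asymptotically best possible.

A bound of the above shape was known for the exponential function [Ab]. In that case *we halve the exponent again*, replacing the last term by $\exp(Cd^{\,t/2}\log d)$.

Both results come from one inequality, which bounds from below the distance between the vector of monomials in the values and any subspace of small dimension defined over a given number field. The Siegel–Shidlovskii theorem follows from the mere fact that this distance is not zero.

One expects the last term to be replaceable by a power of $d$. We do not prove this (see 3.5).

### Plan

1. The Lindemann–Weierstrass theorem in large degree
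2. Values of $E$-functions and subspaces of small dimension
3. Measures of algebraic independence

N.B. $E$-functions are taken in the strict sense, that of condition (**G**) in [A2, 2.1]. The *height* of an integer polynomial is the largest modulus of its coefficients.

# 1. The Lindemann–Weierstrass theorem in large degree

1.1. We first state the results on the exponential function. They are proved in 3.3.

THEOREM 1.1.1. *Let $\alpha_1,\dots,\alpha_t$ be algebraic numbers, linearly independent over $\mathbb Q$. There is a constant $C$ such that, for $d\ge2$, every non-zero $P\in\mathbb Z[X_1,\dots,X_t]$ of degree $\le d$ and height $\le H$ satisfies*
$$\log|P(e^{\alpha_1},\dots,e^{\alpha_t})|\ge-Cd^t\log H-\exp(Cd^{\,t/2}\log d).$$

THEOREM 1.1.2. *For every $\varepsilon>0$ there is a constant $C$ such that every non-zero $P\in\mathbb Z[X]$ of degree $\le d$ and height $\le H$ satisfies*
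$$|P(e)|\ge H^{-(1+\varepsilon)d},$$
*provided that $d\ge C$ and $\log\log H\ge C\sqrt d\,\log d$.*

Ably [Ab] proved the first statement with $d^t$ in place of $d^{t/2}$; see [Se] for an explicit measure obtained by interpolation determinants. In Mahler's measure for $e$ [M], the exponent is $d+O(d^2\log d/\log\log H)$. This comes down to $(1+\varepsilon)d$ only when $\log\log H$ is of order $d\log d$.

1.2. Here is an informal account of where the square root comes from. Let $M$, of order $d^t$, be the number of monomials in use. We consider $N$ derivatives of an auxiliary function at the origin, and $T$ derivatives at the point $1$ along a space of solutions of dimension less than $M$.

A very small value of $P$ makes $T$ of these linear forms almost dependent on the others. On the logarithmic scale, this gains about $NT\log N$. Apart from a fixed fraction of that gain, we lose about $N^2\log d$ at the origin and $MT^2\log T$ at $1$. So $N/T$ must be of order $M$, and $\log N$ of order $M\log d$.

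For a system with constant coefficients, *every* solution is entire of exponential type, and the loss at $1$ drops to $MT^2\log d$. The two losses now balance when $N/T=\sqrt M$.

# 2. Values of $E$-functions and subspaces of small dimension

2.1. Let $K\subset\mathbb C$ be a number field. For each place $v$, let $|\ |_v$ extend the usual absolute value on $\mathbb Q$, and put $\epsilon_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Let $v_0$ be the place given by the inclusion in $\mathbb C$, and put $\kappa=1/\epsilon_{v_0}$.

A $K$-vector space with a chosen basis carries the maximum norm at finite places and the hermitian norm at infinite places. So do its dual and its exterior powers. A norm without an index is taken at $v_0$. For $x\ne0$, put
$$h(x)=\sum_v\epsilon_v\log\|x\|_v\ \ge0 .$$
The height of a subspace $V$ with basis $x_1,\dots,x_r$ is $h(V)=h(x_1\wedge\dots\wedge x_r)$. It equals the height of its annihilator $V^\perp$ [Sc].

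Let $B$ be a linear map of norm at most $L_v\ge1$ at each place $v$. Then
$$h(BV)\le h(V)+\dim V\cdot\sum_v\epsilon_v\log L_v. \tag{2.1}$$
Indeed, let $x$ be the exterior product of a basis of $V_0=V\cap\ker B$, and let $x\wedge y$ be that of a basis of $V$ extending it. At each place, we may alter the factors of $y$ by elements of $V_0\otimes K_v$ so that $\|x\wedge y\|_v=\|x\|_v\|y\|_v$. This changes neither $x\wedge y$ nor the image of $y$. Summing over $v$ and using $h(x)\ge0$ gives (2.1).

2.2. Let $f=(f_0,\dots,f_\mu)$ be a column of $E$-functions in $K[[z]]$ such that
$$z\frac{df}{dz}=Af,\qquad A\in \mathrm{Mat}_{\mu+1}(K[z]). \tag{2.2}$$
We shall see in 3.1 that this form of the system is no restriction. We call *exponential* the case where $A/z$ is constant, and we put
$$\gamma=\tfrac12\ \text{ in the exponential case},\qquad\gamma=1\ \text{ otherwise}.$$

Let $S_D$ be the space of forms of degree $D$ in $K[X_0,\dots,X_\mu]$, with its basis of monomials $X^{\mathbf i}$. Let $M(D)$ be the dimension of the $K(z)$-span of the monomials $f^{\mathbf i}$ of degree $D$. For large $D$, it is a polynomial in $D$ whose degree $t$ is the homogeneous transcendence degree of $f$ over $K(z)$. We assume $t\ge1$.

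Put $\omega=f(1)$. Evaluation at $\omega$ is an element $\omega_D$ of $S_D^*\otimes_K\mathbb C$. Let $I_D\subset S_D$ be the space of forms vanishing at $\omega$.

THEOREM 2.2.1. *Let $0<\rho<1/\kappa$ and $\lambda>\kappa/(1-\kappa\rho)$. There is a constant $C$ with the following property. If $D\ge C$, and if $W\subset I_D^\perp$ is a $K$-subspace of dimension at most $\rho M(D)$, then*
$$\log\operatorname{dist}(\omega_D,\,W\otimes_K\mathbb C)\ \ge\ -\lambda\,h(W)-D^{\,C M(D)^\gamma}.$$

The proof occupies the rest of this section. The letter $c$ denotes constants greater than $1$, not always the same, that depend only on $K,f,A,\rho,\lambda$.

2.3. *The auxiliary space.* Fix an integer $k\ge3$ so large that
$$\lambda_0:=\Big(\frac1\kappa-\rho-\frac6k\Big)^{-1}>0\qquad\text{and}\qquad\Big(1+\frac1k\Big)^2\lambda_0\le\lambda .$$
Write $M=M(D)$ and $r=\dim W$. We take $D\ge2$ large enough that $M\ge4k^2$. For an integer $T\ge\max(k,D)$, to be chosen at the end, define

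- $z_0=1$, $\ n=\lceil(\rho+1/k)T\rceil$, $\ q=\lceil\sqrt M\,\rceil$ in the exponential case;
- $z_0=0$, $\ n=kT$, $\ q=(k-1)M$ otherwise.

Put $N=qT$. In both cases,
$$n\le kT\le N\le nM-rT,\qquad rT^2\le N^2,\qquad q\le kM^\gamma. \tag{2.3}$$

Let $\mathcal P$ be the space of elements of $K[z]\otimes S_D$ of degree $<n$ in $z$. We give it the basis
$$e_a(z)X^{\mathbf i},\qquad e_a(z)=\frac{(z-z_0)^a}{a!}\quad(0\le a<n).$$
Its dimension is at most $c^T$. All derivatives of $e_a$ at $0$ and at $1$ have modulus at most $1$. They are integers at $z_0$, and at the other point their denominators divide $n!$.

Let $\Phi$ be the fundamental matrix of (2.2), with entries in $K[[z-1]]$, such that $\Phi(1)$ is the identity. For $R\in K[z]\otimes S_D$ and $F=R(z,f)$, put
$$B_bR=\frac{d^b}{dz^b}R(z,\Phi(z)X)\Big|_{z=1}\in S_D,\qquad \varphi_j(R)=F^{(j)}(0)\in K .$$
Since $f=\Phi\omega$ near $1$, we have
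$$F^{(b)}(1)=\omega_D(B_bR). \tag{2.4}$$
The auxiliary space is
$$U=\{R\in\mathcal P:\ w(B_bR)=0\ \text{ for all } w\in W,\ 0\le b<T\}.$$

LEMMA 2.3.1. *There is an integer $0\le g\le D^c$, independent of $T$ and $W$, such that the restrictions of $\varphi_0,\dots,\varphi_{N-1}$ to $U$ have rank at least $N-g$.*

*Proof.* Let $V\subset K((z))$ be the $K(z)$-span of the monomials $f^{\mathbf i}$ of degree $D$. For $w\in W$, define
$$y_w:V\to K((z-1)),\qquad R(z,f)\longmapsto w\big(R(z,\Phi X)\big).$$
This map is well defined. Indeed, if $R$ has polynomial coefficients and $R(z,f)=0$, then (2.4) puts every $B_bR$ in $I_D$, where $w$ vanishes. The map $y_w$ is $K(z)$-linear. It commutes with $d/dz$, because $f$ and $\Phi X$ solve the same system.

The $f^{\mathbf i}$ generate, inside $V$, a vector bundle $\mathcal V$ of rank $M$ on $\mathbb P^1_K$. It is a quotient of $\mathcal O\otimes S_D$. Fix finitely many homogeneous generators, with coefficients in $K[z]$, of the ideal of homogeneous relations of $f$ over $K(z)$. Their products with monomials have bounded degree in $z$, and they span the kernel of $\mathcal O\otimes S_D\to\mathcal V$ generically. Hence
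$$\deg\mathcal V\le c\dim S_D .$$

We write $\mathcal V(l)$ for the twist by $l\cdot\infty$. As $\mathcal V$ is globally generated, $h^0(\mathcal V(n-1))=nM+\deg\mathcal V$. The image $\bar{\mathcal P}$ of $\mathcal P$ in $V$ lies in $H^0(\mathcal V(n-1))$ and has dimension at least $nM$.

Let $\mathcal E\subset\mathcal V(n-1)$ be the subsheaf defined at the point $1$ by the conditions $\operatorname{ord}_1y_w\ge T$ for $w\in W$. The image of $U$ in $V$ is $\bar U=\bar{\mathcal P}\cap H^0(\mathcal E)$. Therefore
$$\dim\bar U\ge nM-rT\ge N,\qquad h^0(\mathcal E)\le\dim\bar U+\deg\mathcal V. \tag{2.5}$$
The derivation $\partial=z(z-1)\,d/dz$ preserves the stalks of $\mathcal E$ at all finite points. It maps $\mathcal E(l)$ into $\mathcal E(l+1+\deg A)$ for every $l$.

Let $F\in\bar U$ be non-zero. Let $V_F$ be the $K(z)$-span of $F$ and its derivatives, of dimension $s\le M$, and let $\mathcal F=\mathcal E\cap V_F$. Then $F\wedge\partial F\wedge\dots\wedge\partial^{s-1}F$ is a non-zero global section of a twist of $\det\mathcal F$ by at most $cs^2$. By Riemann–Roch, its order $\nu$ at $0$ satisfies
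$$\nu\le\deg\mathcal F+cs^2\le h^0(\mathcal E)+cM^2 .$$

Choose a basis $G_1,\dots,G_s\in K[[z]]$ of the stalk $\mathcal F_0$, and let $\nu_0$ be the least order of these series. Express the $\partial^iF$ in this basis. They all have order at least $\operatorname{ord}_0F$, so Cramer's rule gives
$$\operatorname{ord}_0F\le\nu+\nu_0 .$$

It remains to bound $\nu_0$. The operator $z\,d/dz$ acts on $\mathcal F_0/z\mathcal F_0$. This is a subspace of $\mathcal V_0/z\mathcal V_0$, which is a quotient of $S_D$ with the action induced by $A(0)$. Its eigenvalues are thus sums of $D$ eigenvalues of $A(0)$. The coefficient of $z^{\nu_0}$ is a non-zero linear form on $\mathcal F_0/z\mathcal F_0$, and $z\,d/dz$ multiplies this form by $\nu_0$. Hence $\nu_0\le cD$.

Together with (2.5), these inequalities show that every non-zero $F\in\bar U$ has order less than $\dim\bar U+g$, for a suitable $g\le D^c$. Exactly $\dim\bar U$ different orders occur in $\bar U$, so at most $g$ of the integers $0,\dots,N-1$ fail to occur. The $\varphi_j$ indexed by the orders that do occur are independent on $U$. ∎

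2.4. *Estimates at the two points.* We begin with the point $1$.

LEMMA 2.4.1. *We have*
$$h(U)\le T\,h(W)+cN^2\log D+(1-z_0)\,rT(n+T)\log N .$$

*Proof.* Consider $B=(B_0,\dots,B_{T-1}):\mathcal P\to S_D^{\,T}$. Then $U^\perp$ is the image under the transpose of $B$ of the space $W^T$, which has dimension $rT$ and height $T\,h(W)$.

We have $z^b\Phi^{(b)}=A_b\Phi$, where $A_0$ is the identity and $A_{b+1}=zA_b'+A_b(A-b)$. So if $\delta$ is a denominator for the coefficients of $A$, then $\delta^b$ is one for $\Phi^{(b)}(1)$. By Leibniz's rule, the entries of $B$ have the common denominator $\delta^T(n!)^{1-z_0}$.

Let $v$ be infinite. On the disc $|z-1|\le1/2$, the coefficients of $e_a(z)(\Phi X)^{\mathbf i}$ are holomorphic and bounded by $c^D$. By Cauchy's inequality, the entries of $B_b$ are at most $c^D2^b\,b!$.

In the exponential case, $\Phi=\exp((z-1)A(1))$. Differentiating $(\Phi X)^{\mathbf i}$ $b$ times at $1$ then amounts to applying to $X^{\mathbf i}$ the $b$-th power of a fixed linear derivation. On $S_D$, this derivation multiplies the sum of the moduli of the coefficients by at most $cD$. The entries of $B_b$ are therefore at most $(1+cD)^b$.

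In both cases,
$$\|B\|_v\le D^{cT}\,T^{(1-z_0)T}\qquad(v\text{ infinite}). \tag{2.6}$$
The lemma follows from (2.1), since $n,T\le N$ and $rT^2\le N^2$. ∎

LEMMA 2.4.2. *Suppose that $T\ge g$ and $\operatorname{dist}(\omega_D,W\otimes\mathbb C)\le N^{-N}$. Then*
$$\frac1\kappa(N-T)(T-g)\log N\le h(U)+cN^2\log D+z_0\,Nn\log N .$$

*Proof.* Let $u$ be the exterior product of a basis of $U^\perp$. By 2.3.1, there is a set $J\subset\{0,\dots,N-1\}$ with at least $N-g$ elements such that
$$\Omega=u\wedge\bigwedge_{j\in J}\varphi_j\ne0 .$$
We bound $\Omega$ at every place and use $h(\Omega)\ge0$.

*Finite places.* Let $\delta_l\le c^{l+1}$ be a common denominator of the numbers $f_i^{(j)}(0)$ with $j\le l$. In a product of $D$ such numbers of total order at most $N$, the $i$-th largest order is at most $N/i$. The product therefore has the denominator
$$\prod_{i=1}^D\delta_{\lfloor N/i\rfloor}\le c^{D+N(1+\log D)}\le D^{cN}.$$
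So the $\varphi_j$ with $j<N$ have a common denominator at most $D^{cN}(n!)^{z_0}$. Hence
$$\sum_{v\text{ finite}}\epsilon_v\log\frac{\|\Omega\|_v}{\|u\|_v}\le cN^2\log D+z_0\,Nn\log N .$$

*Infinite places.* From $|f_i^{(j)}(0)|_v\le c^{j+1}$ and Leibniz's rule we get
$$\|\varphi_j\|_v\le c^T(cD)^j\qquad(j\ge0). \tag{2.7}$$
Hadamard's inequality gives $\|\Omega\|_v\le D^{cN^2}\|u\|_v$.

*The place $v_0$.* Write $\omega_D=w+w'$, with $w\in W\otimes\mathbb C$ and $\|w'\|\le N^{-N}$. For $0\le b<T$, put
$$\ell_b=\sum_{b\le j<N}\frac{\varphi_j}{(j-b)!},\qquad \ell_b'=w'\circ B_b-\sum_{j\ge N}\frac{\varphi_j}{(j-b)!}.$$
Taylor's formula for the entire function $F^{(b)}$, combined with (2.4), shows that
$$\ell_b-\ell_b'=w\circ B_b\in U^\perp\otimes\mathbb C .$$
For $x>0$ we have
$$\sum_{j\ge N}\frac{x^j}{(j-b)!}\le\frac{x^Ne^x}{(N-b)!}\le x^Ne^{x+N}N^{T-N}.$$
With (2.6) and (2.7), this yields
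$$\|\ell_b'\|\le D^{cN}N^{T-N}\qquad(0\le b<T).$$
For $T\le b<N$, put $\ell_b=\ell_b'=\varphi_b$. These forms have norm at most $D^{cN}$.

The matrix expressing the $\ell_b$ in terms of the $\varphi_j$ is unitriangular, with entries in $[0,1]$. The entries of its inverse are therefore bounded by $2^N$. Use this inverse to expand $\Omega$, and replace each $\ell_b$ by $\ell_b'$, as the factor $u$ allows.

We obtain at most $N^N$ terms, with coefficients bounded by $2^{N^2}$. A non-zero term involves $|J|\ge N-g$ distinct indices $b$, of which at least $T-g$ are less than $T$. Thus
$$\|\Omega\|\le D^{cN^2}\,N^{-(N-T)(T-g)}\,\|u\|.$$

Adding the contributions of all places, and recalling that $h(u)=h(U)$ and $\epsilon_{v_0}=1/\kappa$, proves the lemma. ∎

2.5. *End of the proof of 2.2.1.* In the exponential case, $Nn\le(\rho+2/k)NT$. In the other case,
$$rT(n+T)\le\rho\,\frac{k+1}{k-1}\,NT\le\Big(\rho+\frac3k\Big)NT .$$
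If $T\ge kg$, then $(N-T)(T-g)\ge(1-2/k)NT$. If moreover the distance is at most $N^{-N}$, the last two lemmas give, after division by $T$,
$$\Big(\frac1\kappa-\rho-\frac5k\Big)N\log N\le h(W)+c_1\,qN\log D,$$
where $c_1$ is one of our constants.

Put $T_0=D^{\,c_2q}$, where the integer constant $c_2\ge kc_1$ is large enough that $T_0\ge\max(k,D,kg)$. For $T\ge T_0$, the last term above is at most $k^{-1}N\log N$. So for every $T\ge T_0$,
$$\operatorname{dist}(\omega_D,W\otimes\mathbb C)\le N^{-N}\quad\Longrightarrow\quad N\log N\le\lambda_0\,h(W).$$

Take the least $T\ge T_0$ for which $N\log N>\lambda_0h(W)$. The distance then exceeds $N^{-N}$. If $T=T_0$, then $N\log N\le(qT_0)^2\le D^{CM^\gamma}$ by (2.3). If $T>T_0$, put $N'=q(T-1)$. By the minimality of $T$,
$$N\log N\le(N/N')^2\,N'\log N'\le(1+1/k)^2\lambda_0\,h(W)\le\lambda\,h(W).$$
Q.E.D.

*Remark* 2.6. Lemma 2.3.1 is a form of Shidlovskii's lemma, proved by the Fuchs-type argument of Bertrand and Beukers [BB]. Bertrand [Ber2] proved the Siegel–Shidlovskii theorem by means of an interpolation determinant, in Laurent's sense, formed at the two points $0$ and $1$; see also Gasbarri [Ga]. The inequality $h(\Omega)\ge0$ is an elementary instance of Bost's slope inequality [Bo]. The use of unequal multiplicities at points of unequal arithmetic cost goes back to Bertrand's refinement [Ber1] of the Schneider–Lang criterion.

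# 3. Measures of algebraic independence

3.1. *Application: the Siegel–Shidlovskii theorem.* Put $m(D)=\dim S_D/I_D$. For large $D$, it is a polynomial whose degree is the homogeneous transcendence degree of $\omega$.

The relations of degree $D$ of $f$ over $K[z]$ form a saturated submodule of $K[z]\otimes S_D$. Its specialization at $1$ lies in $I_D$, so $m(D)\le M(D)$.

On the other hand, $W=I_D^\perp$ has dimension $m(D)$ and is at distance zero from $\omega_D$. Theorem 2.2.1 therefore forces $m(D)>\rho M(D)$ for large $D$. *Thus $m$ has degree $t$*, which is the Siegel–Shidlovskii theorem for (2.2).

To pass to arbitrary $E$-functions $E_i$ and an algebraic point $\xi\ne0$, first replace $z$ by $\xi z$, so that the point becomes $1$. Let $K$ contain all the Taylor coefficients. We use André's theorem [A1, §4]:

*Every $E$-function is annihilated by a non-zero differential operator over $\overline{\mathbb Q}(z)$ that has no finite singularity other than $0$, and at worst a regular singularity at $0$.*

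Written as a monic polynomial in $\theta=z\,d/dz$, such an operator has coefficients in $\overline{\mathbb Q}[z]$. Applying a $K$-linear projection $\overline{\mathbb Q}\to K$ to them, we may take them in $K[z]$. Finitely many of the $\theta^jE_i$, including the $E_i$ themselves, then form a solution $f$ of a system (2.2).

If the $E_i$ already solve a system regular at the point considered, the added functions are linear combinations of them with coefficients regular there. Neither transcendence degree changes, and we recover [A2, 2.3.1].

3.2. *Application: polynomials.* We keep the notation of 2.2 and 3.1.

THEOREM 3.2.1. *Let $\Lambda=2\kappa(2\kappa t)^t$; if $\kappa=1$, one may instead take any $\Lambda>1$. There is a constant $C$ such that, for $d\ge C$, every form $Q\in\mathbb Z[X_0,\dots,X_\mu]$ of degree $d$ and height $\le H$ with $Q(\omega)\ne0$ satisfies*
$$\log|Q(\omega)|\ge-\Lambda\,m(d)\log H-\exp(Cd^{\,\gamma t}\log d).$$

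*Proof.* Choose a real $\tau>1$ such that $\rho_0=1-(1-1/\tau)^t$ satisfies
$$\rho_0<\frac1\kappa,\qquad\frac{\kappa(\tau-1)^t}{1-\kappa\rho_0}<\Lambda .$$
If $\kappa=1$, the second fraction equals $\tau^t$, and any $\tau$ close to $1$ will do. Otherwise take $\tau=2\kappa t$, for which $\rho_0\le1/(2\kappa)$.

Next choose $\rho\in(\rho_0,1/\kappa)$ and $\lambda>\kappa/(1-\kappa\rho)$ with $\lambda(\tau-1)^t<\Lambda$, and put $D=\lceil\tau d\rceil$. As $m$ is eventually a polynomial of degree $t$, we have for large $d$
$$m(D)-m(D-d)\le\rho\,m(D)\le\rho M(D),\qquad\lambda\,m(D-d)\le\Lambda\,m(d).$$

Let $W$ be the annihilator of $Y=I_D+QS_{D-d}$. The ideal $I=\bigoplus_D I_D$ is prime and does not contain $Q$. So $\dim W=m(D)-m(D-d)$, and 2.2.1 applies.

Fix finitely many homogeneous generators of $I$. Take a basis $(x_i)$ of $Y$ consisting of products of these generators with monomials, together with $m(D-d)$ products of $Q$ with monomials. Let $x$ be its exterior product, and put
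$$\eta=\sum_i\log\|x_i\|-\log\|x\|\ \ge0 .$$
Hadamard's inequality at the places other than $v_0$ gives
$$h(W)=h(x)\le m(D-d)\log\|Q\|+c\dim S_D-\eta/\kappa .$$

The distance from $\omega_D$ to $W\otimes\mathbb C$ is the norm of the restriction of $\omega_D$ to $Y\otimes\mathbb C$. This equals the norm of the contraction of $x$ by $\omega_D$, divided by $\|x\|$. Hence
$$\operatorname{dist}(\omega_D,W\otimes\mathbb C)\le e^\eta\sum_i\frac{|x_i(\omega)|}{\|x_i\|}\le e^\eta c^D\,|Q(\omega)| .$$

Insert these two bounds in 2.2.1. Since $\lambda>\kappa$, the terms in $\eta$ can be dropped, and we obtain
$$\log|Q(\omega)|\ge-\Lambda\,m(d)\log\|Q\|-D^c-D^{\,CM(D)^\gamma}.$$
The theorem follows, because $\|Q\|\le H(d+1)^\mu$ and $M(D)=O(d^t)$. Q.E.D.

3.3. We now give the statements announced in the introduction.

COROLLARY 3.3.1. *Let $E_1,\dots,E_p$ be $E$-functions and let $\xi$ be a non-zero algebraic number. Let $t\ge1$ be the transcendence degree over $\overline{\mathbb Q}(z)$ of the $E_i$ and all their derivatives. Consider polynomials $P\in\mathbb Z[X_1,\dots,X_p]$ of degree $\le d$ and height $\le H$ that do not vanish at $(E_1(\xi),\dots,E_p(\xi))$.*

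i) *There is a constant $C$ such that, for $d\ge2$,*
$$\log|P(E_1(\xi),\dots,E_p(\xi))|\ge-Cd^t\log H-\exp(Cd^t\log d).$$

ii) *Suppose that $\xi$ and the Taylor coefficients are rational, and that $1,E_1,\dots,E_p$ solve a system over $\mathbb Q(z)$ with no pole at $\xi$. Let $m(d)$ be the dimension over $\mathbb Q$ of the span of the monomials of degree $\le d$ in the $E_i(\xi)$. For every $\varepsilon>0$ there is a constant $C$ such that, for $d\ge C$,*
$$\log|P(E_1(\xi),\dots,E_p(\xi))|\ge-(1+\varepsilon)\,m(d)\log H-\exp(Cd^t\log d).$$

*Proof.* Form $f$ as in 3.1, including $f_0=1$. Homogenize $P$ to degree $d$ and apply 3.2.1. In i), the finitely many small values of $d$ are covered by increasing $d$ and $C$. In ii), we have $K=\mathbb Q$ and $\kappa=1$. The added functions do not enlarge the $\mathbb Q$-span of the values, so the two meanings of $m(d)$ agree. ∎

By Dirichlet's box principle, the coefficient $(1+\varepsilon)m(d)$ in ii) cannot be lowered below $m(d)-1$.

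*Proof of 1.1.1 and 1.1.2.* Take $f=(1,e^{\alpha_1z},\dots,e^{\alpha_tz})$, which falls under the exponential case. The $t$ exponentials are algebraically independent functions, so $I=0$ by 3.1. Theorem 3.2.1 with $\gamma=1/2$ gives 1.1.1, small values of $d$ being treated as above.

For $f=(1,e^z)$, we have $\kappa=1$ and $m(d)=d+1$. Taking $\Lambda=1+\varepsilon/2$, we get
$$\log|P(e)|\ge-\big((1+\varepsilon/2)(d+1)+1\big)\log H$$
as soon as $d\ge C$ and $\log\log H\ge C\sqrt d\log d$. This implies 1.1.2. ∎

3.4. *Application: approximation by algebraic points.* Here the second term no longer depends on $t$, except through the constant. We return to the notation of 2.2.

THEOREM 3.4.1. *There is a constant $C$ with the following property. Let $\beta\in\overline{\mathbb Q}^{\,\mu+1}$ be a non-zero point at which $I$ vanishes. Let $h(\beta)$ be its absolute height, and suppose that $[K(\beta):K]\le\Delta$, where $\Delta\ge2$. Then*
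$$\log\|\omega-\beta\|\ge-C\Delta^{1+1/t}\,h(\beta)-\exp(C\Delta^\gamma\log\Delta).$$

*Proof.* We may assume that $\|\omega-\beta\|\le1$. Take $\rho=1/(2\kappa)$, $\lambda=3\kappa$ and $D=\lceil c\Delta^{1/t}\rceil$, with $c$ so large that 2.2.1 applies and $\Delta\le\rho M(D)$.

The evaluations on $S_D$ at the conjugates of $\beta$ over $K$ span a subspace defined over $K$. It has dimension at most $\Delta$ and annihilates $I_D$; call it $W$. Heights are invariant under extension of the ground field, so Hadamard's inequality gives $h(W)\le\Delta D\,h(\beta)$. The distance from $\omega_D$ to $W\otimes\mathbb C$ is at most $c^D\|\omega-\beta\|$. Since $M(D)=O(\Delta)$, the result follows from 2.2.1. Q.E.D.

*Remarks* 3.5. i) We do not know whether $\gamma=1/2$ is admissible for every system. The obstacle in the proof is the factor $T^T$ in (2.6), which reflects the branching at $0$ of the other solutions of (2.2).

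ii) If the last term in 3.3.1 could be replaced by a power of $d$, the field generated by the values would have finite transcendence type. The present method does not reach this. For each anomalous linear form it gains only a factor $\log N$ over the cost of an ordinary one, so $N$ must be exponential in a power of $d$.

## BIBLIOGRAPHY

[Ab] M. ABLY, Une version quantitative du théorème de Lindemann–Weierstrass, *Acta Arith.* **67** (1994), 29–45.

[AF1] B. ADAMCZEWSKI and C. FAVERJON, Algebraic independence measures for values of $E$-functions and $M$-functions, arXiv:2502.09999.

[AF2] ——, The Siegel–Shidlovskii method revisited, arXiv:2611.02907.

[A1] Y. ANDRÉ, Séries Gevrey de type arithmétique, I. Théorèmes de pureté et de dualité, *Ann. of Math.* **151** (2000), 705–740.

[A2] ——, Séries Gevrey de type arithmétique, II. Transcendance sans transcendance, *Ann. of Math.* **151** (2000), 741–756.

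[Ber1] D. BERTRAND, A transcendence criterion for meromorphic functions, in *Transcendence Theory: Advances and Applications*, Academic Press (1977), 187–193.

[Ber2] ——, Le théorème de Siegel–Shidlovsky revisité, in *Number Theory, Analysis and Geometry*, Springer (2012), 51–67.

[BB] D. BERTRAND and F. BEUKERS, Équations différentielles linéaires et majorations de multiplicités, *Ann. Sci. École Norm. Sup.* **18** (1985), 181–192.

[Beu] F. BEUKERS, A refined version of the Siegel–Shidlovskii theorem, *Ann. of Math.* **163** (2006), 369–379.

[Bo] J.-B. BOST, Algebraic leaves of algebraic foliations over number fields, *Publ. Math. IHÉS* **93** (2001), 161–221.

[Br] W. D. BROWNAWELL, Effectivity in independence measures for values of $E$-functions, *J. Austral. Math. Soc. Ser. A* **39** (1985), 227–240.

[Ga] C. GASBARRI, Horizontal sections of connections on curves and transcendence, *Acta Arith.* **158** (2013), 99–128.

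[L] S. LANG, A transcendence measure for $E$-functions, *Mathematika* **9** (1962), 157–161.

[M] K. MAHLER, Zur Approximation der Exponentialfunktion und des Logarithmus, I, *J. reine angew. Math.* **166** (1932), 118–136.

[N] YU. V. NESTERENKO, Estimates for the orders of zeros of functions of a certain class and applications in the theory of transcendental numbers, *Izv. Akad. Nauk SSSR Ser. Mat.* **41** (1977), 253–284.

[Sc] W. M. SCHMIDT, On heights of algebraic subspaces and diophantine approximations, *Ann. of Math.* **85** (1967), 430–472.

[Se] A. SERT, Une version effective du théorème de Lindemann–Weierstrass par les déterminants d'interpolation, *J. Number Theory* **76** (1999), 94–119.
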